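\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{Intro}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Points without typical behaviour]{Local Dimension on Points without Typical Behaviour for Bernoulli Convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bernoulli convolution $\nu_\beta$ on the null set of points where its local dimension is not $1$. For all $\beta\in(1,2)$ outside a set of Hausdorff dimension zero, we prove that its $L^q$-spectrum equals $\min\{q-1,\ q\log 2/\log\beta-\dim_H U_\beta\}$ for every real $q$, where $U_\beta$ is the set of points with a unique $\beta$-expansion. Below the Komornik--Loreti constant, again outside a set of dimension zero, we find the local dimension at every point. It equals $1$ off $U_\beta$, and the number of expansions of each point off $U_\beta$ grows at the rate $\log(2/\beta)$. Finally, we prove that in almost every direction, every line through the open unit square cuts the Sierpi\'nski carpet in a set of dimension $\log 8/\log 3-1$.
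\end{abstract}

\maketitle

\section{Introduction}

The dimension theory of self-similar measures with overlaps is well developed at almost every point. Much less is known at the remaining points, which are the ones that decide the multifractal structure. This paper is concerned with them, first of all for the classical Bernoulli convolutions.

Fix $1<\beta<2$. Let $\nu_\beta$ be the law of $\sum_{j\ge1}a_j\beta^{-j}$, where the digits $a_j\in\{0,1\}$ are independent and unbiased. Its support is $I=[0,1/(\beta-1)]$. A sequence of digits with sum $x$ is an \emph{expansion} of $x$, and $N_n(x)$ counts the words of length $n$ that begin an expansion of $x$. We call $x$ \emph{typical} if the local dimension $d(x)$ of $\nu_\beta$ exists and equals $1$. This is equivalent to $N_n(x)=(2/\beta)^{n+o(n)}$.

At the other extreme lies the set $U_\beta$ of points with only one expansion, on which $d(x)=\log2/\log\beta$. Below the golden ratio $\beta_G$ it consists of the two endpoints of $I$ \cite{EJK}. It is countable below the Komornik--Loreti constant $\beta_{KL}=1.787\ldots$, and has positive dimension above it \cite{GS}. Its dimension is a continuous function of $\beta$ \cite{KKL,AK}.

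The measure $\nu_\beta$ is absolutely continuous for almost every $\beta$ \cite{So}, indeed outside a set of dimension zero \cite{Sh1}. For these parameters Lebesgue-almost every point is typical \cite{MaS,Ke}. Shmerkin \cite{Sh2} proved that, outside a set of parameters of dimension zero, no point has local dimension less than $1$. This gives the $L^q$-spectrum for $q\ge0$; see \cite{BF,CS} for later developments.

The other half of the multifractal problem concerns the points where $\nu_\beta$ is small, and the $L^q$-spectrum for $q<0$. It has been solved for some Pisot parameters \cite{Fe}. For generic parameters it was taken up by Jordan, Shmerkin and Solomyak \cite{JSS}, who obtained bounds. Feng and Sidorov \cite{FS} showed that for $\beta<\beta_G$ the numbers $N_n(x)$ grow exponentially at every interior point. Baker \cite{Ba1} improved their rate, without reaching $\log(2/\beta)$. For almost every $\beta<\sqrt2$ the sharp rate follows by writing $\nu_\beta$ as a convolution of two absolutely continuous measures. For generic $\beta>\sqrt2$, as far as we know, neither the set of local dimensions nor the negative part of the spectrum had been determined.

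Our first result says that below the golden ratio only the endpoints are exceptional.

\begin{Intro}\label{T1}
For all $\beta\in(1,\beta_G)$ outside a set of Hausdorff dimension zero, every interior point of $I$ is typical and has a normal expansion.
\end{Intro}

An expansion is \emph{normal} if all the words of each given length occur in it with the same frequency. Baker \cite{Ba2} obtained this for words of length one. Theorem \ref{T1} applies to explicit parameters too, such as the root $1.5213\ldots$ of $\beta^3=\beta+2$. Some exceptions are unavoidable, since for Pisot $\beta$ almost no point is typical \cite{FS}.

Above the golden ratio there are more points with a unique expansion. In a larger range of parameters we show that they are the only obstruction.

\begin{Intro}\label{T2}
The following holds for all $\beta\in(1,\beta_{KL})$ outside a set of Hausdorff dimension zero, and for Lebesgue-almost every $\beta$ with $\dim_HU_\beta<1/2$. The local dimension of $\nu_\beta$ exists at every $x\in I$, and
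$$d(x)=1\ \text{ if }x\notin U_\beta,\qquad d(x)=\frac{\log2}{\log\beta}\ \text{ if }x\in U_\beta .$$
\end{Intro}

The proofs do not depend on the digits being $0$ and $1$. Consider any system with base $\beta$ and $k>\beta$ real digits whose attractor is an interval $I$. Write $\nu$ for its uniform self-similar measure, $U$ for its set of points with a unique expansion, and
$$\gamma=\log(k/\beta),\qquad \alpha=\log k/\log\beta>1 .$$
We call the system \emph{admissible} if it is exponentially separated and Lebesgue-almost every point is typical. A \emph{branching set} is, roughly, a set from which one can always return to it in two different ways within a bounded time. (See Section \ref{S2} for the definitions.) We obtain:

\begin{main}\label{TA}
If an admissible system has a branching set, then every $x\in I\setminus U$ is typical and has a normal expansion.
\end{main}

Slices of the Sierpi\'nski carpet are another case to which this applies.

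\begin{Cor}\label{C1}
For almost every direction, every line in that direction that meets the open unit square intersects the Sierpi\'nski carpet in a set of Hausdorff and box dimension $\log8/\log3-1$.
\end{Cor}

For almost every line this is Marstrand's theorem \cite{Mar}, and the upper bound for every line is due to Shmerkin \cite{Sh2}. In rational directions the statement is false \cite{MS}.

Without any branching hypothesis we compute the whole $L^q$-spectrum $\tau$.

\begin{main}\label{TB}
Let the system be admissible and put $s=\dim_HU$. Then:

\noindent{\bf a)} $\tau(q)=\min\{q-1,\ q\alpha-s\}$ for every $q\in\R$.

\noindent{\bf b)} For $1\le a\le\alpha$, the set of points of upper local dimension at least $a$ has Hausdorff dimension at most $1-(1-s)\frac{a-1}{\alpha-1}$. The set $\{d=\alpha\}$ has Hausdorff dimension $s$.

In particular, both assertions hold for $\nu_\beta$ for all $\beta\in(1,2)$ outside a set of Hausdorff dimension zero.
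\end{main}

Thus the spectrum of a generic Bernoulli convolution has one corner, at $q=-(1-s)/(\alpha-1)$. In the range of Theorem \ref{T2} the multifractal formalism fails: the Legendre transform of $\tau$ is positive on $(1,\alpha)$, but no point has its local dimension there.

Two questions are left open. When $\dim_HU_\beta\ge1/2$ we determine the $L^q$-spectrum but not all the level sets of $d$. Also, we cannot treat a parameter such as $\beta=3/2$, where we do not know that almost every point is typical.

Our argument has a loose parallel in the work of Catsigeras, Tian and Vargas \cite{CTV} on points without physical-like behaviour. They mix an exceptional measure into a measure of large entropy, at almost no cost, and then realize the mixture by orbits. Our mixture serves the opposite purpose. We take a distribution on blocks of digits whose projection to $I$ is flat, and we mix into it a distribution on the exceptional blocks. This costs a bounded factor per block. If the expansions of some point branched while using exceptional blocks too often, the self-similar measure of the mixture would be too heavy at that point. This is ruled out by Shmerkin's theorem \cite{Sh2}, which is our main tool. A uniform upper bound for many measures thereby yields a uniform lower bound for one. Building digits block by block, and giving up a few blocks, is also the scheme of Bloom and Croot \cite{BC} for integers in several bases.

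\medskip
\noindent{\bf Organization of the paper.} Section \ref{S2} collects the definitions and the results that we quote. Section \ref{S3} contains the lemmas, and in Section \ref{S4} we deduce the theorems from them.

\section{Definitions}\label{S2}

\subsection{Expansions and typical points}

\begin{Def} (Systems.)
A \emph{system} is a number $\beta>1$ together with a set $A\subset\R$ of $k>\beta$ digits, such that the interval $I=\frac1{\beta-1}[\min A,\max A]$ is the union of the intervals $I_a=(a+I)/\beta$, $a\in A$. For a word $w=a_1\ldots a_n$ put
$$\pi(w)=\sum_ja_j\beta^{-j},\qquad T_wx=\beta^n\big(x-\pi(w)\big),\qquad I_w=T_w^{-1}I.$$
Then $T_{uv}=T_v\circ T_u$. The same formula defines $\pi$ on $A^{\mathbb N}$, and $\nu$ is the image under $\pi$ of the uniform Bernoulli measure. For $J\subset I$ let
$$E_n(x,J)=\{w\in A^n:T_wx\in J\},\qquad N_n(x,J)=\#E_n(x,J).$$
We omit $J$ when $J=I$. Thus $E_n(x)$ is the set of prefixes of length $n$ of the expansions of $x$, and $N_n(x)$ is nondecreasing in $n$.
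\end{Def}

\begin{Def} (Typical points, and the sets $U$ and $S$.)
The local dimension $d(x)$ is the limit of $\log\nu(B(x,r))/\log r$ as $r\to0$, and the upper local dimension is the upper limit. The point $x$ is \emph{typical} if $d(x)=1$. We put
$$S=\{x\in I:N_1(x)\ge2\},\qquad U=\{x\in I:N_n(x)=1\text{ for all }n\}.$$
\end{Def}

\begin{Rem}\label{Rac}
If $\nu$ has a density $f$, then almost every point of $I$ is typical (cf.\ \cite{MaS}). Indeed, $f\ge(\beta/k)^n f\circ T_w$ almost everywhere, so $\{f>0\}$ fills a fixed proportion of every $I_w$. By Lebesgue's theorems on density and differentiation, $f>0$ and $d=1$ almost everywhere on $I$.
\end{Rem}

\subsection{Exponential separation}

\begin{Def} (Admissible systems.)
Let $\Delta_n$ be the minimum of $|\pi(u)-\pi(v)|$ over distinct $u,v\in A^n$. It is nonincreasing in $n$. The system is \emph{exponentially separated} if there is $c>0$ with $\Delta_n\ge c^n$ for infinitely many $n$. It is \emph{admissible} if, in addition, Lebesgue-almost every point of $I$ is typical.
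\end{Def}

\begin{Thm}[{\cite[Theorem 6.2 and Lemma 1.7]{Sh2}}]\label{TSh}
Let $0<\lambda<1$, let $p$ be a probability vector on a finite set $D\subset\R$, and let $\mu$ be the law of $\sum_j\lambda^jX_j$, with the $X_j$ independent of law $p$. Suppose that, for some $c>0$ and infinitely many $n$, distinct elements of $D^n$ give sums $\sum_{j\le n}\lambda^jd_j$ at distance at least $c^n$. Then for every $q>1$ the $L^q$-dimension of $\mu$ is
$$\min\Big\{1,\ \frac{\log\sum_dp_d^q}{(q-1)\log\lambda}\Big\}.$$
In particular, if $\max p\le\lambda$, then $\sup_x\mu(B(x,r))\le r^{1-o(1)}$ as $r\to0$.
\end{Thm}

\begin{Thm}[\cite{Ho,Sh1}]\label{Texc}
For all $\beta\in(1,2)$ outside a set of Hausdorff dimension zero, the system $(\beta,\{0,1\})$ is exponentially separated and $\nu_\beta$ is absolutely continuous.
\end{Thm}

By Remark \ref{Rac} these systems are admissible. Garsia \cite{Ga} proved the same two properties for the algebraic integers of norm $\pm2$ whose conjugates lie outside the unit circle. The root of $\beta^3=\beta+2$ is one of them.

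\subsection{Viable and branching sets}

\begin{Def}
A set $J\subset I$ is \emph{viable} if it is a finite union of nondegenerate intervals, contains $S$, and satisfies $N_1(x,J)\ge1$ for all $x\in J$. It is \emph{branching} if, moreover, there is $L$ such that $N_L(x,J)\ge2$ for all $x\in J$.
\end{Def}

The interval $I$ is viable. If $J$ is viable and $x\in J$, then $N_n(x,J)$ is nondecreasing in $n$. If $J$ is branching, then $N_n(x,J)\ge2^{\lfloor n/L\rfloor}$ on $J$.

\subsection{The $L^q$-spectrum}

\begin{Def}
Let $\Theta(r,q)$ be the supremum of $\sum_i\nu(B(x_i,r))^q$ over the families of disjoint closed balls of radius $r$ centred in $I$. The \emph{$L^q$-spectrum} is
$$\tau(q)=\lim_{r\to0}\frac{\log\Theta(r,q)}{\log r}.$$
The existence of this limit is part of Theorem \ref{TB}.
\end{Def}

\section{The key lemmas}\label{S3}

We begin with three elementary facts. For the digits $0,1$, versions of a) and c) are known \cite{FS,KKL}. Denote by $F_n$ the set of words $w\in A^n$ such that $E_n(x)=\{w\}$ for some $x\in I$. Every subword of such a word is again of this kind. Hence $\#F_n$ is submultiplicative, and we may put
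$$h=\lim_n\tfrac1n\log\#F_n=\inf_n\tfrac1n\log\#F_n .$$

\begin{Lem}\label{Lelem}
Consider any system.

\noindent{\bf a)} For each $K>0$ there is $C$ such that, for all $x\in I$ and $n\ge1$, at most $CnN_n(x)$ words $w\in A^n$ satisfy $\dist(x,I_w)\le K\beta^{-n}$. Consequently, if $K\ge|I|$,
\begin{equation}\label{mass}
k^{-n}N_n(x)\le\nu\big(B(x,K\beta^{-n})\big)\le Cn\,k^{-n}N_n(x).
\end{equation}

\noindent{\bf b)} If $J$ is viable and $x\in J$, then $N_n(x)\le kn\,N_n(x,J)$.

\noindent{\bf c)} $\dim_HU=h/\log\beta$.
\end{Lem}

By \eqref{mass}, a point $x$ is typical if and only if $\frac1n\log N_n(x)\to\gamma$, and $d=\alpha$ on $U$.

\begin{proof}
{\bf Part a).} The words in question are those with $\dist(T_wx,I)\le K$. Take one that is not in $E_n(x)$, and let $j<n$ be the length of its longest prefix in $E_j(x)$. After $j+1$ digits the orbit of $x$ is outside $I$, say to its left. For $y$ to the left of $I$, the point $T_ay$ is again to the left, and
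$$\dist(T_ay,I)=\beta\dist(y,I)+(a-\min A).$$
So all the later digits of $w$ equal $\min A$, except possibly for a bounded number at the end. The right side is symmetric. Each prefix is therefore continued in a bounded number of ways, and the total is $O\big(\sum_{j\le n}N_j(x)\big)=O(nN_n(x))$. The estimate \eqref{mass} follows because $\nu$ is the average of $k^n$ probabilities carried by the intervals $I_w$.

{\bf Part b).} Since $S\subset J$ and $J$ is viable, $N_j(x,S)\le N_n(x,J)$ for $j\le n$. Also $N_{j+1}(x)\le N_j(x)+(k-1)N_j(x,S)$. Sum over $j<n$ and use $N_n(x,J)\ge1$.

{\bf Part c).} The intervals $I_w$ with $w\in F_n$ cover $U$, which gives the upper bound. Assume $h>0$, and let $Y$ be the set of sequences all of whose prefixes belong to $\bigcup_nF_n$. It is a subshift, and by compactness its topological entropy is $h$.

Let $\omega\in Y$. Then $\pi(\omega)$ is a limit of points $x_n$ with $E_n(x_n)=\{\omega_1\ldots\omega_n\}$, so the orbit of $\pi(\omega)$ along $\omega$ stays in the closure of $I\setminus S$. Hence $\pi(\omega)\in U$ unless this orbit hits an endpoint of some $I_a$. Thus $\pi(Y)\setminus U$ is countable.

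By a), applied at a point with $N_n=1$, any ball of radius $\beta^{-n}$ meets $O(n)$ of the intervals $I_w$ with $w\in F_n$. Take an ergodic measure of entropy $h$ on $Y$. By the Shannon--McMillan--Breiman theorem, for each $\eps>0$ its restriction to some set of positive measure gives mass $O(e^{-(h-\eps)n})$ to every cylinder of length $n$. The mass distribution principle now gives $\dim_H\pi(Y)\ge(h-\eps)/\log\beta$.
\end{proof}

A function $p$ on $A^m$ is extended to $A^{mn}$ by $p(w_1\ldots w_n)=p(w_1)\cdots p(w_n)$.

\begin{Lem}\label{Lfrost}
Let the system be exponentially separated, and let $p:A^m\to[0,\beta^{-m}]$ have total mass at most $1$. Then, as $n\to\infty$,
$$\sup_{x\in I}\ \sum_{w\in E_{mn}(x)}p(w)\le\beta^{-mn}e^{o(n)}.$$
In particular, $\sup_xN_n(x)\le e^{\gamma n+o(n)}$.
\end{Lem}

\begin{proof}
Since $k>\beta$, we can increase $p$ to a probability vector that is still bounded by $\beta^{-m}$. The digits $\beta^m\pi(w)$, $w\in A^m$, are distinct. With $\lambda=\beta^{-m}$ they satisfy the separation hypothesis of Theorem \ref{TSh}, because $\Delta_{m\lfloor n/m\rfloor}\ge\Delta_n$. The sum is at most the mass of $B(x,|I|\beta^{-mn})$ for the self-similar measure with weights $p$, so that theorem applies. For the last claim take $m=1$ and $p=1/k$.
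\end{proof}

The next lemma lets nearby points share their choices of words. For $X\subset I$, let $c_m(X)$ be the number of intervals $[j,j+1)\beta^{-m}$, $j\in\mathbb Z$, that meet $X$.

\begin{Lem}\label{Lshare}
Let $J$ be viable. There is a constant $C_1$ with the following property. Let $m,M\ge1$ be integers and let $X\subset J$. Assume that either $M=1$, or $N_m(x,J)\ge C_1M$ for all $x\in X$. Then one can choose sets $W(x)\subset E_m(x,J)$, $x\in X$, such that
$$\#W(x)=M,\qquad\#\bigcup_{x\in X}W(x)\le C_1M\,c_m(X).$$
\end{Lem}

\begin{proof}
Fix $\ell>0$ smaller than the length of each component of $J$, and cut $\R$ into cells of length $\ell\beta^{-m}$. For each cell, list the words $w\in A^m$ with $\pi(w)$ in the cell, in increasing order of $\pi(w)$.

We have $E_m(x,J)=\{w:\pi(w)\in x-\beta^{-m}J\}$. Each component of $x-\beta^{-m}J$ is longer than a cell and meets a bounded number of cells. So $E_m(x,J)$ is the union of a bounded number of initial or final segments of the lists. If $C_1$ is large, one of these segments has at least $M$ elements. It then contains the first $M$ or the last $M$ words of a list, and we take those as $W(x)$.

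Each list supplies at most $2M$ words in all. The cells that are used lie within $O(\beta^{-m})$ of $X$, so there are $O(c_m(X))$ of them.
\end{proof}

We come to the main estimate. The number $\rho(x)$ below is the expected proportion of time during which a suitable random expansion of $x$ hardly branches.

\begin{Lem}\label{Lkey}
Let the system be admissible, let $J$ be viable, and let $0<\eps<\min\{\gamma,1\}$. There is $m\ge1$ such that, for every large multiple $t$ of $m$, there is a function $\rho:J\to[0,1]$ with the following properties.

\noindent{\bf a)} $\log N_t(x,J)\ge(\gamma-\eps)\big(1-\eps-\rho(x)\big)t$ for every $x\in J$.

\noindent{\bf b)} If $J$ is branching, then $\rho=0$.

\noindent{\bf c)} If $J=I$, then every $\beta^{-t}$-separated set $X\subset I$ satisfies
$$\sum_{x\in X}e^{(\log\beta-h)\rho(x)t}\le\beta^te^{3\eps t}.$$
\end{Lem}

\begin{proof}
Put $C_2=C_1(|I|+2)$ and $C_3=2C_2+3$. Fix an integer $R$ with $\eps\log R\ge\log(3C_3)$. Then take $m$ large, and put $M=\lceil e^{(\gamma-\eps)m}\rceil>R$. Note that $C_3$ depends on neither $R$ nor $m$.

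\smallskip
{\bf Step 1. Three kinds of points.} Divide $J$ into
\begin{align*}
X_1&=\{x\in J:\ N_m(x,J)\ge C_1M\},\\
X_2&=\{x\in J:\ C_1R\le N_m(x,J)<C_1M\},\\
X_3&=\{x\in J:\ N_m(x,J)<C_1R\}.
\end{align*}
By Lemma \ref{Lshare}, choose sets $W(x)\subset E_m(x,J)$ of cardinality $M$, $R$ and $1$ on $X_1$, $X_2$ and $X_3$ respectively. Let $D_i$ be the union of the sets $W(x)$ over $x\in X_i$. We claim that, for $m$ large,
\begin{equation}\label{sizes}
\#D_1\le C_2M\beta^m,\qquad\#D_2\le\beta^m,\qquad\#D_3\le C_2\beta^m .
\end{equation}
The first and third bounds come from $c_m(I)\le(|I|+2)\beta^m$.

For the second, let $y\in X_2$ and $|x-y|\le\beta^{-m}$. By parts a) and b) of Lemma \ref{Lelem},
$$\nu\big(B(x,\beta^{-m})\big)\le\nu\big(B(y,2\beta^{-m})\big)=O\big(m^2k^{-m}M\big)=O\big(m^2e^{-\eps m}\beta^{-m}\big).$$
Almost every point is typical, so the Lebesgue measure of the set of $x\in I$ satisfying this bound tends to $0$ as $m\to\infty$. Hence $c_m(X_2)=o(\beta^m)$. Since $R$ is fixed, $\#D_2\le C_1R\,c_m(X_2)\le\beta^m$ for $m$ large.

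\smallskip
{\bf Step 2. A random expansion.} Let $t=mn$ and $x\in J$. Put $x_0=x$. Given $x_{j-1}$, choose $w_j$ uniformly in $W(x_{j-1})$ and put $x_j=T_{w_j}x_{j-1}\in J$. This produces a random word $w=w_1\ldots w_n\in E_t(x,J)$. Let $n_i=n_i(w)$ be the number of $j<n$ with $x_j\in X_i$, and define
$$\rho(x)=\E_x[n_3]/n .$$
Each word that can occur has probability
\begin{equation}\label{prob}
\mathbb P_x(w)=M^{-n_1}R^{-n_2}.
\end{equation}
The entropy of $\mathbb P_x$ is at most $\log N_t(x,J)$. Therefore
\begin{equation}\label{entropy}
\log N_t(x,J)\ge\E_x[n_1]\log M .
\end{equation}
If $J$ is branching, then $X_3$ is empty for $m$ large. This proves b).

\smallskip
{\bf Step 3. Visits to $X_2$ are rare.} Consider on $A^m$ the mixture
$$p=\frac{\beta^{-m}}{C_3}\Big(\frac1M\mathbf 1_{D_1}+\mathbf 1_{D_2}+\mathbf 1_{D_3}\Big).$$
It is bounded by $\beta^{-m}$, and its total mass is at most $1$ by \eqref{sizes}. For every word $w$ that can occur, \eqref{prob} gives
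$$p(w)\ge(C_3\beta^m)^{-n}M^{-n_1}=(C_3\beta^m)^{-n}\,\mathbb P_x(w)\,R^{n_2}.$$
Sum over these words and apply Lemma \ref{Lfrost}. For $n$ large and all $x\in J$ we get
$$\E_x\big[R^{n_2}\big]\le C_3^ne^{o(n)}\le(3C_3)^n .$$
By Jensen's inequality and the choice of $R$, we have $\E_x[n_2]\le\eps n$. Thus $\E_x[n_1]\ge(1-\eps-\rho(x))n$, and a) follows from \eqref{entropy}.

\smallskip
{\bf Step 4. Few points visit $X_3$ often.} Let $J=I$, $y\in X_3$ and $w\in E_m(y)$. Each visit to $S$ of the orbit of $y$ along $w$, before time $m$, yields a different word of $E_m(y)$. So there are fewer than $C_1R$ such visits. Deleting the digits read at these visits breaks $w$ into a bounded number of words from $\bigcup_jF_j$. Hence $\#D_3\le e^{(h+\eps)m}$ for $m$ large, and the second mixture
$$p'=\frac1{C_3}\Big(\frac{\beta^{-m}}M\mathbf 1_{D_1}+\beta^{-m}\mathbf 1_{D_2}+e^{-(h+\eps)m}\mathbf 1_{D_3}\Big)$$
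has total mass at most $1$. As in Step 3, and again by Jensen's inequality,
$$\sum_{w\in E_t(x)}p'(w)\ge(C_3\beta^m)^{-n}\,\E_x\big[e^{(\log\beta-h-\eps)mn_3}\big]\ge C_3^{-n}\beta^{-t}e^{(\log\beta-h-\eps)\rho(x)t}.$$
Now sum over $x\in X$. A word belongs to $E_t(x)$ for at most $|I|+1$ points of $X$, so the left sides add up to at most $|I|+1$. For $m$ and $t$ large, $C_3^n\le e^{\eps t}$ and $|I|+1\le e^{\eps t}$. This proves c).
\end{proof}

\section{End of proofs}\label{S4}

\subsection{End of the proof of Theorem \ref{TA}}

We prove a uniform version of the theorem.

\begin{Thm}\label{Tuniform}
Let the system be admissible and let $J$ be branching. Then $\frac1n\log N_n(x,J)\to\gamma$ uniformly on $J$, and every point of $J$ has a normal expansion.
\end{Thm}

Theorem \ref{TA} follows from this. If $x\notin U$, then $T_wx\in S\subset J$ for some word $w$, and $N_{|w|+n}(x)\ge N_n(T_wx,J)$. With Lemma \ref{Lfrost} and \eqref{mass}, this shows that $x$ is typical. Placing $w$ before a normal expansion of $T_wx$ gives a normal expansion of $x$.

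\begin{proof}
The upper bound is in Lemma \ref{Lfrost}. The lower bound follows from parts a) and b) of Lemma \ref{Lkey}, because $N_n(x,J)$ is nondecreasing in $n$.

To construct a normal expansion, fix $l\ge1$ and put $\eta=k^{-2l}$. For $v\in A^l$ let $\varphi=\pm(\mathbf 1_{\{v\}}-k^{-l})$, a function on $A^l$ with sum zero. Take $0<\sigma<\eta$ so small that $p=k^{-l}(1+\sigma\varphi)\le\beta^{-l}$. A word $w=w_1\ldots w_n$ with $\sum_j\varphi(w_j)\ge\eta n$ satisfies $p(w)\ge k^{-ln}e^{\sigma(\eta-\sigma)n}$. By Lemma \ref{Lfrost}, the set $E_{ln}(x)$ contains at most $e^{\gamma ln-\sigma(\eta-\sigma)n+o(n)}$ such words. This is exponentially smaller than $N_{ln}(x,J)$.

Hence there is $n=n(l)$ with the following property. For every $x\in J$, some word of $E_{ln}(x,J)$ contains each $v\in A^l$ among its $n$ blocks with frequency within $k^{-2l}$ of $k^{-l}$. Starting from a point of $J$, follow $R_1$ such words with $l=1$, then $R_2$ with $l=2$, and so on. If $R_l$ grows fast enough, the resulting expansion is normal.
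\end{proof}

\subsection{End of the proofs of Theorem \ref{T1} and Corollary \ref{C1}}

Let $a_-$ and $a_+$ be the least and the greatest digit. Let $[y_-,y_+]$ be the convex hull of $S$, and let $J_\delta$ be $I$ with the open $\delta$-neighbourhoods of its endpoints removed.

\begin{Lem}\label{Lcrit}
Suppose that $y_-<y_+$, that every point of $(y_-,y_+)$ is interior to at least two of the intervals $I_a$, and that $T_{a_-}y_-<y_+$ and $T_{a_+}y_+>y_-$. Then $J_\delta$ is branching for all small $\delta$.
\end{Lem}

\begin{proof}
Choose a compact interval $[z_-,z_+]\subset(y_-,y_+)$ with $T_{a_-}z_-\le z_+$ and $T_{a_+}z_+\ge z_-$. By compactness, if $\delta$ is small then $N_1(x,J_\delta)\ge2$ on $[z_-,z_+]$, and $S\subset J_\delta$. The map $T_{a_-}$ moves a point of $J_\delta$ lying to the left of $z_-$ rightwards by at least $(\beta-1)\delta$, and not beyond $z_+$. So such a point reaches $[z_-,z_+]$ in bounded time without leaving $J_\delta$. The right side is symmetric.
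\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $A=\{0,1\}$ we have $S=[1/\beta,\,1/(\beta(\beta-1))]$. Both inequalities of Lemma \ref{Lcrit} reduce to $\beta(\beta-1)<1$, that is, to $\beta<\beta_G$. Every interior point belongs to some $J_\delta$. Apply Theorems \ref{Texc} and \ref{Tuniform}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
By the symmetries of the carpet it is enough to consider the lines $\{(u,v):u+\theta v=x\}$ with $0<\theta<1$ irrational. Take $\beta=3$ and
$$A=\big\{i+\theta j:\ (i,j)\in\{0,1,2\}^2\setminus\{(1,1)\}\big\}.$$
Then $I=[0,1+\theta]$, and $N_n(x)$ is the number of squares of generation $n$ of the carpet that meet the line. The line meets the open unit square exactly when $x$ is interior to $I$.

The system is exponentially separated unless $\theta$ is a Liouville number. The measure $\nu$ is a projection of the natural measure of the carpet, which is Ahlfors regular with exponent larger than $1$. So $\nu$ is absolutely continuous for almost every $\theta$, by Marstrand's projection theorem \cite[Theorem 9.7]{Mat}. Hence the system is admissible for almost every $\theta$.

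List the digits as $d_1<\dots<d_8$. Checking the cases $\theta<1/2$ and $\theta>1/2$ shows that $d_{j+2}-d_j\le1<|I|$ for all $j$. It follows that $y_-=\theta/3$, that $y_+=1+2\theta/3$, and that each point between them is interior to two of the intervals $I_a$. Moreover $T_0y_-=\theta<y_+$, and the other inequality is symmetric. So Lemma \ref{Lcrit} applies.

Let $x\in J_\delta$. Lemma \ref{Lfrost} bounds the upper box dimension of the slice by $\gamma/\log3=\log8/\log3-1$. Given $\eps>0$, Theorem \ref{Tuniform} provides $n$ such that $N_n(y,J_\delta)\ge M:=\lceil e^{(\gamma-\eps)n}\rceil$ for all $y\in J_\delta$. Starting from $x$, keep $M$ of these words at every step. We obtain nested families of squares meeting the line, with $M^j$ squares of side $3^{-nj}$ at step $j$. Their limit set lies in the slice. A ball of radius $3^{-nj}$ meets a bounded number of the squares of step $j$. By the mass distribution principle, the slice has Hausdorff dimension at least $(\gamma-\eps)/\log3$.
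\end{proof}

\subsection{End of the proof of Theorem \ref{T2}}

Here $A=\{0,1\}$, and we write $\pi_\beta$ for $\pi$. By Theorems \ref{TA} and \ref{Texc}, we only have to find a branching set. The condition that we use extends Sidorov's criterion \cite{Si} for the existence of points with exactly two expansions.

On the compact set $I\setminus\operatorname{int}S$, let $T$ equal $T_0$ to the left of $S$ and $T_1$ to the right. Let $G_L$ be the set of points whose $T$-orbit enters $\operatorname{int}S$ in at most $L$ steps. It is a finite union of open intervals. Put $\widetilde U=I\setminus\bigcup_LG_L$. The $T$-itineraries of the points of $\widetilde U$ form the subshift
$$Y_\beta=\Big\{\omega:\ \sum_{j\ge1}|\omega_{n+j}-\omega_n|\,\beta^{-j}\le1\ \text{ for all }n\ge1\Big\}.$$
The unique expansions are the sequences for which all these inequalities are strict. We note three consequences.

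First, if $\beta<\beta'<2$, then every element of $Y_\beta$ is a unique expansion in base $\beta'$. Second, $Y_\beta=\bigcap_{\beta'>\beta}Y_{\beta'}$, so $h_{top}(Y_\beta)$ is right continuous in $\beta$. Third, $\widetilde U\setminus U_\beta$ is countable, because its points have orbits that hit $\partial S$. So $Y_\beta$ differs by a countable set from the subshift $Y$ in the proof of Lemma \ref{Lelem}, and $h_{top}(Y_\beta)=\dim_HU_\beta\cdot\log\beta$.

Consider the condition
\begin{equation}\label{D}
\pi_\beta(u)\ne\pi_\beta(v)\quad\text{for all distinct sequences $u,v$ that have tails in $Y_\beta$.}
\end{equation}

\smallskip
{\bf Step 1. Condition \eqref{D} yields a branching set.} It implies $N_n(x,\widetilde U)\le1$ for all $x$ and $n$. Let $x\in S$. One of $T_0x$, $T_1x$ is outside $\widetilde U$, so it returns to $S$. Therefore $N_n(x)\ge3$ for some $n$, and at least two words of length $n$ send $x$ into $\bigcup_LG_L$.

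The sets $G_L$ are open and increasing, and $S$ is compact. So there is a single $L$ such that every $x\in S$ satisfies $N_1(x,G_L)\ge1$, and $N_n(x,G_L)\ge2$ for some $n\le L$. Then $J=S\cup G_L$ is viable. Every point of $J$ reaches $S$ within $L$ steps, so $N_{2L}(\cdot,J)\ge2$ on $J$.

\smallskip
{\bf Step 2. Condition \eqref{D} fails for only countably many $\beta<\beta_{KL}$.} By \cite{GS} and the first consequence above, the increasing union $\bigcup_{\beta<\beta_{KL}}Y_\beta$ is countable. So only countably many pairs $(u,v)$ are involved. For each of them, $\beta\mapsto\pi_\beta(u)-\pi_\beta(v)$ is a nonzero analytic function.

\smallskip
{\bf Step 3. Condition \eqref{D} holds for almost every $\beta\ge\beta_{KL}$ with $\dim_HU_\beta<1/2$.} By right continuity, these parameters are covered by countably many intervals $[\beta_1,\beta_2]\subset(\beta_G,2)$ with $2h_{top}(Y_{\beta_2})<\log\beta_1$. Fix one such interval.

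We use the transversality estimate of \cite{So,PS}. There is $C$ such that every power series $g(\lambda)=1+\sum_{j\ge1}g_j\lambda^j$ with $g_j\in\{-1,0,1\}$ satisfies
$$\Leb\{\lambda\in[1/2,2^{-2/3}]:|g(\lambda)|\le r\}\le Cr\qquad\text{for all }r>0.$$
It applies here because $1/\beta_G<2^{-2/3}$.

Suppose that \eqref{D} fails at $\beta\in[\beta_1,\beta_2]$. Then $u$ and $v$ consist of distinct words $u',v'$ of the same length, followed by elements of $Y_{\beta_2}$. There are countably many pairs $(u',v')$, so we may fix one. For each $n$ there are words $u'',v''$ of length $n$ occurring in $Y_{\beta_2}$ such that
$$|\pi_\beta(u'u'')-\pi_\beta(v'v'')|=O(\beta_1^{-n}).$$
After factoring out the first nonzero term, transversality shows that each pair $(u'',v'')$ confines $\beta$ to a set of measure $O(\beta_1^{-n})$. The number of pairs is $e^{2h_{top}(Y_{\beta_2})n+o(n)}$, so the total measure tends to $0$. This ends the proof of Theorem \ref{T2}. \qed

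\subsection{End of the proof of Theorem \ref{TB}}

Recall that $s=h/\log\beta$ by Lemma \ref{Lelem}.

\smallskip
\noindent{\bf a)} For $q\ge0$ the minimum is $q-1$, and the formula is Shmerkin's. Indeed, a disjoint family has $O(1/r)$ balls, each of mass at most $r^{1-o(1)}$ by Theorem \ref{TSh}, and some such family has total mass bounded below. These facts and H\"older's inequality give $\Theta(r,q)=r^{q-1+o(1)}$. From now on let $q<0$.

We first bound $\Theta$ from below. Take about $1/r$ disjoint balls. Their total mass is at most $1$, so convexity gives $\Theta(r,q)\ge c\,r^{q-1}$ for some $c>0$.

Next, take $n$ with $\beta^{-n-1}<2r\le\beta^{-n}$. For each $w\in F_n$ pick $x_w$ with $E_n(x_w)=\{w\}$. By Lemma \ref{Lelem} a), each of these points is within $\beta^{-n}$ of $O(n)$ others, and $\nu(B(x_w,r))=O(nk^{-n})$. So at least $e^{hn-o(n)}$ of the balls $B(x_w,r)$ can be chosen disjoint, and
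$$\Theta(r,q)\ge e^{hn-o(n)}k^{-qn}=r^{q\alpha-s+o(1)} .$$

For the upper bound, fix a small $\eps>0$ and apply Lemma \ref{Lkey} with $J=I$. Let $t$ be the least multiple of $m$ with $\max\{|I|,1\}\beta^{-t}\le r$. The set $X$ of centres of a disjoint family of balls of radius $r$ is $\beta^{-t}$-separated. By \eqref{mass} and part a) of Lemma \ref{Lkey},
$$\nu(B(x,r))\ge k^{-t}N_t(x)\ge\beta^{-t}e^{-\gamma\rho(x)t-(\gamma+1)\eps t}.$$
Since $0\le\rho(x)\le1$, we have
$$e^{-q\gamma\rho(x)t}\le e^{(\log\beta-h)\rho(x)t}\,\max\big\{1,\ e^{(-q\gamma-\log\beta+h)t}\big\}.$$
Part c) of Lemma \ref{Lkey} now gives
\begin{align*}
\sum_{x\in X}\nu(B(x,r))^q&\le e^{O(\eps t)}\,\beta^{(1-q)t}\max\big\{1,\ e^{(-q\gamma-\log\beta+h)t}\big\}\\
&=e^{O(\eps t)}\max\big\{\beta^{-(q-1)t},\ \beta^{-(q\alpha-s)t}\big\},
\end{align*}
where the implied constant depends only on $q$ and $\gamma$. Let $r\to0$ and then $\eps\to0$. This proves a).

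\smallskip
\noindent{\bf b)} Put $q=-(1-s)/(\alpha-1)\le0$, so that $\tau(q)=q-1$ by a). Let $\eps>0$. If the upper local dimension at $x$ is at least $a$, then $\nu(B(x,r))\le r^{a-\eps}$ for infinitely many $r$ of the form $2^{-n}$.

For a fixed $r$, a maximal disjoint family of balls with this property has at most
$$\Theta(r,q)\,r^{-q(a-\eps)}=r^{-1-q(a-1-\eps)+o(1)}$$
members. The balls of twice the radius cover all the points that have the property at this $r$. Summing over $n$ and letting $\eps\to0$, we find that the set in question has dimension at most $1+q(a-1)$, as claimed.

For $a=\alpha$ this bound equals $s$, and it is attained because $d=\alpha$ on $U$. The last assertion of the theorem follows from Theorem \ref{Texc} and Remark \ref{Rac}. \qed

\end{document}
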